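\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}{Question}
\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\sM}{\mathsf M}

\begin{document}
\title{Finitely presented infinite-dimensional division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{division rings, finite presentation, Kurosh problem, universal localization, noncommutative rank}
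\subjclass[2020]{16K40, 16S15, 16S10}

\begin{abstract}
For every finitely generated field $k$ we construct a division $k$-algebra that is infinite-dimensional over its center and finitely presented as a ring. In particular, infinite finitely presented division rings exist in every characteristic.
\end{abstract}
\maketitle

\section{Introduction}

A commutative field that is finitely generated as an algebra over a subfield is finite-dimensional over it, and a field that is finitely generated as a ring is finite. The attempt to extend these forms of the Nullstellensatz to division rings goes back at least to Kurosh \cite{Kur}. Amitsur \cite{Am} proved that a finitely generated division algebra over an uncountable field is algebraic, and Goodearl and Letzter \cite{GL} showed that many familiar quotient division rings are not finitely generated over any base field.

Bell, Small, and Smoktunowicz \cite{BSS} built primitive algebraic algebras of polynomially bounded growth as a step towards a finitely generated infinite-dimensional division algebra. Their questions single out two finiteness conditions that might rule out such examples: finite Gelfand-Kirillov dimension and finite presentation \cite[Questions 2 and 4]{BSS}. Two recent preprints of OpenAI go much further than the examples of \cite{BSS}. The first \cite{O1} solves the Kurosh problem for division rings. It imposes infinitely many relations, enlarging a base field of characteristic zero as it proceeds. The second \cite{O2} gives a finitely presented infinite-dimensional nil algebra.

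We show that a division algebra can be infinite-dimensional even if it has only finitely many generators and finitely many relations.

\begin{thm}\label{main}
Let $k$ be a finitely generated field. Then there is a division $k$-algebra $D$ that is infinite-dimensional over its center and finitely presented as a ring.
\end{thm}

The presentation is an ordinary one: $D\cong\mathbb Z\langle x_1,\dots,x_n\rangle/(f_1,\dots,f_m)$, and no inverses are adjoined.

\begin{cor}\label{cor}
In every characteristic there is an infinite division ring that is finitely presented as a ring and has solvable word problem. Over every finitely generated field there is a finitely presented simple artinian algebra that is not algebraic.
\end{cor}

Our examples contain free algebras. They therefore do not settle Question 2 of \cite{BSS}, which asks for finite Gelfand-Kirillov dimension.

The proof has two halves. In the first we write down a finitely presented ring $R$ whose relations run a Turing machine, and we map $R$ to a complete valued division ring. The machine searches for elements of $R$ with nonzero image, and the relations make each such element invertible. Hence $R$ is local. The use of a machine is in the tradition of Higman \cite{Hi}, and the self-reference is handled by the recursion theorem, as in the fixed-point tilings of \cite{DRS}.

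In the second half we prove that the maximal ideal of $R$ is zero. This rests on a linear isoperimetric inequality in which length and area are replaced by ranks of tensors. The main tool is Proposition \ref{extract}, which adapts ideas on noncommutative rank due to Cohn \cite{Co}, Fortin and Reutenauer \cite{FR}, and Ivanyos, Qiao, and Subrahmanyam \cite{IQS}. The last step is a linear analogue of the perimeter method of McCammond and Wise \cite{MW}. The idea that a small cancellation theory should produce division rings is due to Rips; see \cite{AKPR} for a different theory of this kind.

Section 2 collects facts on division rings of fractions, and \S3 contains the estimates for tensors. The ring $R$ is defined in \S4 and is shown to be local in \S5. We prove the isoperimetric inequality in \S6 and Theorem \ref{main} in \S7. Some questions are listed in \S8.

\section{Division rings of fractions}

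We use the following known results.

\begin{prop}\label{known}
Let $E$ be a division ring and let $G$ be a free group acting on $E$ by automorphisms.
\begin{enumerate}
\item The skew group ring $E\rtimes G$ and the tensor ring of any $E$-bimodule are free ideal rings. Universally inverting all full matrices over a free ideal ring gives a division ring containing it \cite[Chapters 2 and 7]{Co}, \cite{LL}. For $E\rtimes G$ we denote this division ring by $E(G)$. Over a field, the free algebra and the free group algebra on a set give the same division ring.
\item For any bi-ordering of $G$, the division subring generated by $E\rtimes G$ in the Mal'cev-Neumann series ring is $E(G)$ \cite{Le,LL,DHS}.
\item Up to isomorphism over $E\rtimes G$, the ring $E(G)$ is the only division ring generated by $E\rtimes G$ with the following property \cite{Hu,DHS}: if $H\le G$ is finitely generated, $\chi:H\to\mathbb Z$ is a homomorphism, and $\chi(t)=1$, then the powers of $t$ are linearly independent over the division subring generated by $E$ and $\ker\chi$.
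\item If a division ring $K$ is generated by the image of a ring $A$, then universally inverting all square matrices over $A$ that become invertible over $K$ gives a local ring with residue ring $K$ \cite[\S7.2]{Co}.
\end{enumerate}
\end{prop}

By (2), a subgroup $G'\le G$ and a $G'$-stable division subring $E'\subseteq E$ generate a copy of $E'(G')$ inside $E(G)$.

\begin{notn}\label{basic}
The following is fixed through \S7.
\begin{enumerate}
\item $k$ is an infinite finitely generated field, and $k_0$ is a finitely generated subring with field of fractions $k$. Unadorned tensor products are over $k$.
\item $F_0,F_1,F_2,F_3$ are free groups of rank two, $F=F_0*F_1$, and $\Gamma=F\times F_2\times F_3$.
\item For a $k\Gamma$-module $N$, the group $\Gamma$ acts on the tensor algebra $T(N)$, and hence on the division ring $K_0$ obtained from $T(N)$ by Proposition \ref{known}(1). We put $K(N)=K_0(F)(F_2)(F_3)$. This division ring is generated by $T(N)\rtimes\Gamma$.
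\item $C_1\subset B\subset C$ are the division rings $k(F_1)$, $k(F)(F_2)$, and $B(F_3)$. Thus $C=K(0)\subseteq K(N)$.
\item If $X=\sum c_gg\in k\Gamma$ and $z$ lies in a $k\Gamma$-bimodule, then $X(z)=\sum c_g\,gzg^{-1}$. Matrices over $k\Gamma$ act on columns in the same way.
\item If $V$ is a right and $V'$ a left $C$-vector space, then $V\otimes V'$ is a right $k\Gamma$-module by $(v\otimes v')g=vg\otimes g^{-1}v'$.
\end{enumerate}
\end{notn}

\begin{lem}\label{lift}
Let $N$ be a $k\Gamma$-module.
\begin{enumerate}
\item Let $f$ be a homomorphism from $T(N)\rtimes\Gamma$ to a local ring. If the induced map to the residue ring extends to $K(N)$, then so does $f$.
\item If $N$ has a computable basis on which $\Gamma$ acts computably, then $K(N)$ is computable, uniformly in these data.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Full matrices over $T(N)$ become invertible over the residue ring, hence over the local ring. So $f$ extends to $K_0$. The extension is unique and is therefore $\Gamma$-equivariant. Repeat the argument for $K_0\rtimes F$ and for the two remaining factors.

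(2) It suffices to pass from a computable $E$, with a computable action of a free group $G$, to $E(G)$. Use the language of rings with a symbol for inversion, where $0^{-1}=0$. Take as axioms those of division rings, the diagram of $E\rtimes G$, and the independence statements of Proposition \ref{known}(3), written for all tuples of terms in $E$ and $\ker\chi$. These axioms are recursively enumerable, and all their models satisfy the same equations between closed terms. By the completeness theorem each such equation is provable or refutable, so a search decides it.
\end{proof}

For a ring $E$, we let $a\otimes b\in E\otimes E$ act on any $E$-bimodule by $z\mapsto azb$.

\begin{lem}\label{solve}
Let $E\supseteq C$ be a division $k$-algebra. Consider a possibly infinite system $\sum_l X_{il}(z_l)=c_i$ in finitely many unknowns, with $X_{il}\in k\Gamma$ and $c_i\in E$. Suppose that $\sum_i\xi_i(c_i)=0$ whenever finitely many $\xi_i\in E\otimes E$ satisfy $\sum_i\xi_iX_{il}=0$ for all $l$. Then the system has a solution in a division $k$-algebra containing $E$.
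\end{lem}

\begin{proof}
Let $M$ be the $k$-central $E$-bimodule generated by the $z_l$ and an element $e$ commuting with $E$, subject to $\sum_lX_{il}(z_l)=c_ie$. The hypothesis gives $e\neq0$. Embed the tensor ring of $M$ in a division algebra and take the elements $z_le^{-1}$.
\end{proof}

\section{Ranks of tensors}

In this section $V$ is a right and $V'$ a left $C$-vector space. The left and right \emph{supports} of $x\in V\otimes V'$ are the smallest $k$-subspaces $L,L'$ with $x\in L\otimes L'$. Their common dimension is $\rk x$. Ranks in $V\otimes_EV'$, for a division subring $E$, are dimensions over $E$. We write $x^{\oplus n}\in V^n\otimes V'^n$ for the direct sum of $n$ copies of $x$.

A \emph{standard family of length $m$ in $F_i$}, for odd $m\geq3$, is a finite family
$$X_b=\sum_{j=1}^m(-1)^{j-1}p_{b,j}\in kF_i$$
in which the $p_{b,j}$ are distinct and together freely generate a subgroup of $F_i$. Note that $X_b(z)=z$ if $z$ commutes with $F_i$.

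\begin{lem}\label{expand}
Let $p_1,\dots,p_t$ freely generate a subgroup of $F_i$. Let $(E,E')$ be $(k,C_1)$ if $i=0$, let it be $(k,k)$ if $i=1,2$, and let it be $(B,B)$ if $i=3$. If $L\subseteq V$ is a finite-dimensional $E$-subspace, then the kernel of
$$(L\otimes_EE')^t\longrightarrow V,\qquad (v_j\otimes c_j)_j\longmapsto\sum_jv_jp_jc_j,$$
has $E'$-dimension at most $\dim_EL$. The mirror statement holds for $V'$ and the $p_j^{-1}$.
\end{lem}

\begin{proof}
Let $G$ be the group generated by the $p_j$, together with $F_1$ if $i=0$, and put $Q=E(G)\subseteq C$. There is a derivation $\delta:E[G]\to(Q\otimes_EQ)^t$ that kills $E$, kills $F_1$ if $i=0$, and sends $p_j$ to $1\otimes1$ in the $j$-th summand. It extends to the universal localization $Q$ and kills $E'$.

Using a $Q$-basis of $V$, define $\delta:V\to(V\otimes_EQ)^t$ with $\delta(vc)=\delta(v)c+v\delta(c)$. Applying $\delta$ to a relation shows that the kernel, regarded as a subset of $(V\otimes_EQ)^t$, lies in $\delta(L)Q$. This space has $Q$-dimension at most $\dim_EL$. Finally, elements of $(L\otimes_EE')^t$ that are independent over $E'$ remain independent over $Q$ in $(V\otimes_EQ)^t$.
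\end{proof}

\begin{lem}\label{sylv}
Let $(X_b)$ be a standard family of length $m$ in $F_i$ with $i\le2$, and let $E'$ be as in Lemma \ref{expand}. For $x_b\in V\otimes V'$, the image of $\sum_bx_bX_b$ in $V\otimes_{E'}V'$ has rank at least $(m-2)\sum_b\rk x_b$.
\end{lem}

\begin{proof}
Put $r=\sum_b\rk x_b$, and let $L_b,L_b'$ be the supports of $x_b$. Our tensor is the image of a tensor of rank $mr$ under maps $\bigoplus_b(L_b\otimes E')^m\to V$ and $\bigoplus_b(E'\otimes L_b')^m\to V'$. By Lemma \ref{expand}, applied to $\sum L_b$ and $\sum L_b'$, each map has kernel of dimension at most $r$.
\end{proof}

For $F_3$ we need a stronger statement, one that remains useful modulo arbitrary relations with coefficients in $B$. We shall specialize central variables, using the following facts about matrices over $B[t_1,\dots,t_r]$. Substituting elements of $k$ never increases the rank, and some substitution preserves the ranks of finitely many given matrices. Both facts follow, one variable at a time, from diagonal reduction over a polynomial ring over a division ring, since $k$ is infinite.

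For commutative $B$ the next lemma is well known \cite{FR,IQS}. We follow the method of \cite{IQS}.

\begin{lem}\label{blowup}
Let $f_1,\dots,f_t:Z\to L$ be linear maps of finite-dimensional $B$-spaces with $\dim\sum_jf_j(Z')\ge\dim Z'$ for every subspace $Z'\subseteq Z$. Then there are $n\geq1$ and $T_j\in M_n(k)$ such that $A(T)=\sum_jf_j\otimes T_j$ is injective.
\end{lem}

\begin{proof}
Let $r_n$ be the largest rank of $A(T)$ for matrices of size $n$. It is also the rank at generic matrices. We claim that $n$ divides $r_n$. Adjoin central variables $x_{j,r,l}$ to $B$, with $0\le r<n$ and $l\in\mathbb Z/n$, and let $\sigma$ shift $l$. The skew function field $\Delta=B(x)(u;\sigma)$ has right basis $1,u,\dots,u^{n-1}$ over $B(x)(u^n)$. In this basis the elements $\sum_rx_{j,r,0}u^r$ act by matrices whose entries are algebraically independent and central. Thus $r_n$ is $n$ times the rank of a matrix over $\Delta$.

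We can therefore choose $n$ with $r_n/n$ maximal, and $A_0=A(T)$ of rank $r_n$. Choose bases in which $A_0=\operatorname{diag}(I,0)$, and let $G=\operatorname{diag}(I,0)$ be the map in the opposite direction. For tuples $H_1,\dots,H_h$ of $n\times n$ matrices, form the block matrix with $h+1$ diagonal blocks $A_0$ and with superdiagonal blocks $A(H_1),\dots,A(H_h)$. It is a value of $A$, so its rank is at most $(h+1)r_n$. Hence the Schur complement obtained by eliminating the identity blocks vanishes. Its corner block gives
$$A(H_1)GA(H_2)\cdots GA(H_h)(\ker A_0)\subseteq\operatorname{im}A_0 .$$

Let $U$ be the smallest subspace containing $\ker A_0$ and stable under all $GA(H)$. Then $\sum_HA(H)U\subseteq A_0U$. If $Z'\subseteq Z$ is spanned by the coordinates of elements of $U$, then $\sum_HA(H)U=(\sum_jf_j(Z'))^n$. It follows that
$$n\dim Z'\le\dim U-\dim\ker A_0\le n\dim Z'-\dim\ker A_0,$$
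so $\ker A_0=0$.
\end{proof}

\begin{prop}\label{extract}
Let $(W_b)$ be a standard family of length $m$ in $F_3$, let $b_0$ be an index, and let $L\subseteq V$ and $L'\subseteq V'$ be finite-dimensional $B$-subspaces. There are $n\geq1$ and $B$-linear maps $\alpha:V^n\to V^{(m-2)n}$ and $\beta:V'^n\to V'^{(m-2)n}$ such that
$$(\alpha\otimes\beta)\Big(\big(\textstyle\sum_bx_bW_b\big)^{\oplus n}\Big)=x_{b_0}^{\oplus(m-2)n}\qquad\text{for all }x_b\in L\otimes L'.$$
\end{prop}

\begin{proof}
Define $B$-linear maps $\lambda:\bigoplus_bL^m\to V$ and $\lambda':\bigoplus_bL'^m\to V'$ by
$$\lambda(v_{b,j})=\sum(-1)^{j-1}v_{b,j}p_{b,j},\qquad \lambda'(v'_{b,j})=\sum p_{b,j}^{-1}v'_{b,j}.$$
Then $\sum x_bW_b=(\lambda\otimes\lambda')(\bigoplus_bx_b^{\oplus m})$.

Let $f_{b,j}:\ker\lambda\to\bigoplus_bL$ place the $(b,j)$-coordinate in the $b$-th summand. By Lemma \ref{expand}, a subspace of $\ker\lambda$ has dimension at most that of the span of its coordinates. So Lemma \ref{blowup} applies to the $f_{b,j}$, and likewise on the other side. Taking a common multiple $n$, we find that generic $n\times mn$ matrices $\phi_b$ induce a map $\phi=\bigoplus_b1\otimes\phi_b$ that is injective on $(\ker\lambda)^n$. Likewise generic matrices $\psi_b$ induce a map $\psi$ that is injective on $(\ker\lambda')^n$.

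Take generic $mn\times mn$ matrices $g_b$. Let $\phi_b$ consist of the first $n$ rows of $g_b$, and let $\psi_b$ consist of rows $n+1,\dots,2n$ of $(g_b^{-1})^T$. Specialize the $g_b$ to invertible matrices over $k$, keeping both injectivity statements. Let $\pi$ and $\pi'$ consist of the last $(m-2)n$ rows of $g_{b_0}$ and $(g_{b_0}^{-1})^T$, and regard them as zero on the other summands. Then
$$\phi_b\psi_b^T=0,\qquad\phi_{b_0}\pi'^T=0,\qquad\pi\psi_{b_0}^T=0,\qquad\pi\pi'^T=I.$$

By injectivity there is a $B$-linear map $\gamma$ such that $\pi+\gamma\phi$ kills $(\ker\lambda)^n$. Hence $\pi+\gamma\phi=\alpha\lambda^{\oplus n}$ for some $B$-linear $\alpha$. Similarly $\pi'+\gamma'\psi=\beta\lambda'^{\oplus n}$. Apply the tensor product of these two maps to $\bigoplus_bx_b^{\oplus mn}$. Three of the four terms vanish, and the fourth is $x_{b_0}^{\oplus(m-2)n}$.
\end{proof}

\section{The presentation}

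We attach a finitely presented ring to each Turing machine. Every choice in this section can be made by an algorithm.

\begin{notn}
Let $w$ generate an infinite cyclic group commuting with $\Gamma$, and let $s$ be a variable.
\begin{enumerate}
\item $\Sigma$ is the finite set consisting of $s$, $w^{\pm1}$, $-1$, ring generators of $k_0$, and the free generators of the $F_i$ with their inverses.
\item A \emph{program} is a nonempty word $p=p_0\square\cdots\square$, where $p_0$ is a word in $\Sigma\cup\{+\}$. We write $n=n(p)$ for the length of $p$ and $\ell=\ell(p)$ for the length of $p_0$.
\item If $p_0=u_1+\cdots+u_r+u_{r+1}$ with $u_j\in\Sigma^*$, then $a_p$ is the sum of the monomials $u_1,\dots,u_r$.
\item $\sM$ is a deterministic Turing machine with input alphabet $\Sigma\cup\{+\}$, blank $\square$, and one tape, which is infinite to the right.
\end{enumerate}
\end{notn}

To a program $p$ we attach two kinds of words of length $n$ in a finite alphabet $\cA$ depending on $\sM$.

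A \emph{register word} $(p,j,r)$, with $0\le j\le n$ and $1\le r\le4$, is $p$ with every letter labelled by $r$ and with the $j$-th letter marked. There is no mark if $j=0$.

A \emph{configuration} has three tracks. The first contains $p$. The second describes $n$ tape cells, with the position and state of the head. The third has a single mark, which serves as a clock. Its \emph{successor} is obtained by performing one step of $\sM$ and moving the clock one place to the right. There is no successor if $\sM$ has halted, or if the head or the clock would leave the word.

Let $c_p$ be the initial configuration for input $p_0$, with the clock in the first place. We call $p$ \emph{live} if the sequence of successors of $c_p$ ends in a halting state. This is decidable. If $p$ is live, then $\sM$ halts on $p_0$ in fewer than $n$ steps. If $\sM$ halts on $p_0$, then $p_0\square^t$ is live for large $t$.

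We introduce unknowns $[\omega]_1,[\omega]_2$ for $\omega\in\cA^*$, subject to the following \emph{rules}.
\begin{enumerate}
\item[(R1)] $[\omega]_1=[\omega]_2$ for every $\omega$.
\item[(R2)] $[p,0,2]=[p,0,1]$, $[p,0,3]=0$, and $[p,0,4]=w$.
\item[(R3)] For $1\le j\le n$ put $r_t=[p,j-1,t]$. According as the $j$-th letter of $p$ is $x\in\Sigma$, $+$, or $\square$, the quadruple $([p,j,t])_{t}$ equals
$$(r_1,r_2x,r_3,r_4w),\qquad(r_1,r_1,r_2+r_3,r_4w),\qquad\text{or}\qquad(r_1,r_2,r_3,r_4w).$$
\item[(R4)] If a configuration $c$ attached to $p$ has successor $c'$, then $[c]=[c']$. If it has none, then $[c]=[p,n,3]-[p,n,4]$ when its state is halting, and $[c]=[p,0,1]$ otherwise.
\item[(R5)] $[\omega]=0$ if $\omega$ is neither a register word nor a configuration.
\item[(R6)] $[c_p]=0$.
\end{enumerate}
Each scalar equation counts as one rule. The omitted subscripts are $1$, except that they are $2$ in a rule that multiplies by a letter of $F$.

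Put $Z_p=[p,0,1]_1$. Rules (R1)--(R5) are triangular, and their general solution is
\begin{equation}\label{values}
[\omega]_1=[\omega]_2=Z_pb_\omega+e_\omega .
\end{equation}
Here $p$ is the program to which $\omega$ is attached, $b_\omega$ is a sum of subwords of $p_0$, and $e_\omega\in w\mathbb Z[w]$. For the words in (R5) the right side is $0$. Rule (R6) then says that
\begin{equation}\label{inverse}
Z_pa_p=w^{n+1}\ \text{ if $p$ is live},\qquad Z_p=0\ \text{ otherwise}.
\end{equation}

We now encode the unknowns in two variables $y_1,y_2$. For $i=1,2$ choose a standard family $(X^i_a)_{a\in\cA\cup\{\#\}}$ in $F_i$ of length $\kappa+2$, where $\kappa\ge2|\cA|^2\geq8$. For $\omega=a_1\cdots a_h$ put
$$S^i_\omega=X^i_\#X^i_{a_1}\cdots X^i_{a_h}.$$
Since $\sum_\omega\xi_\omega S^i_\omega=\xi_\emptyset X^i_\#+\sum_a(\sum_\omega\xi_{\omega a}S^i_\omega)X^i_a$, Lemma \ref{sylv} and induction give
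\begin{equation}\label{slots}
\rk\xi_\omega\le\kappa^{-|\omega|-1}\rk\sum_{\omega'}\xi_{\omega'}S^i_{\omega'}
\end{equation}
for every finitely supported family $\xi_\omega\in V\otimes V'$.

We interpret $[\omega]_i$ as $S^i_\omega(y_i)$, and we shall make $s$ commute with $F_1$. Every multiplier $x$ of an unknown $[\omega]_i$ then commutes with $F_i$, so that $[\omega]_ix=S^i_\omega(y_ix)$. Also $w=S^i_\omega(w)$. Thus the rules fall into finitely many families of the form
\begin{equation}\label{family}
S^{i_1}_{\omega_1}(Y_1)+S^{i_2}_{\omega_2}(Y_2)+S^{i_3}_{\omega_3}(Y_3)=0 .
\end{equation}
Within a family the $i_l$ and $Y_l$ are fixed, and each $Y_l$ is $0$, $\pm w$, or $\pm y_{i_l}x$ with $x\in\Sigma\cup\{1\}$. The words $\omega_1,\omega_2,\omega_3$ have equal length. The triples that occur form a regular language over $\cB=\cA^3$, since only the format of the words and neighbouring letters need to be checked.

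Choose a deterministic finite automaton for each family. We use $d$ coordinates, indexed by triples $(f,z,l)$ consisting of a family $f$, a state $z$ of its automaton, and $l\in\{1,2,3\}$. Define the following.
\begin{itemize}
\item The matrix $P_\emptyset$ has one row for each family $f$. This row has entry $X^{i_l}_\#$ at $(f,z,l)$ when $z$ is the initial state.
\item For $b=(b_1,b_2,b_3)\in\cB$, the $d\times d$ matrix $Q_b$ has entry $X^{i_l}_{b_l}$ in row $(f,z,l)$ and column $(f,z\cdot b,l)$.
\item The column $Y$ has entry $Y_l$ at $(f,z,l)$ when $z$ is accepting.
\end{itemize}
All other entries are zero. For $u\in\cB^*$ put $P_{ub}=P_uQ_b$. Each entry of $P_u(Y)$ is then zero or the left side of a rule \eqref{family}, and every rule occurs in this way.

Put $Q_*=0$. Let $c$ be the total number of terms in all entries of all the $Q_b$. Choose a standard family $(W_b)_{b\in\cB\cup\{*\}}$ in $F_3$ of length $m\ge c+|\cB|+3$. Let $q$ be a column of $d$ variables, and put $\cG=\{y_1,y_2,q_1,\dots,q_d\}$. Choose a standard family $(H_g)_{g\in\cG}$ in $F_0$ of length $6|\cG|+3$.

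Let $R=R(\sM)$ be the $k_0$-algebra generated by $k_0[\Gamma\times\langle w\rangle]$, $s$, and $\cG$, with the relations
\begin{align}
&\gamma s=s\gamma&&\text{for the two generators $\gamma$ of $F_1$},\tag{P1}\\
&H_g(s)=gw&&(g\in\cG),\tag{P2}\\
&W_b(q)=Q_b(q),\quad W_*(q)=Yw^2,\quad P_\emptyset(q)=0&&(b\in\cB).\tag{P3}
\end{align}

\begin{lem}\label{rules}
The ring $R$ is finitely presented and is generated by $\Sigma$. The elements $S^i_\omega(y_i)$ of $R$ satisfy all the rules.
\end{lem}

\begin{proof}
The ring $k_0$ and the group $\Gamma\times\langle w\rangle$ are finitely presented, and (P2) expresses $\cG$ in terms of $\Sigma$. The $W_b$ commute with the entries of $P_u$. Hence $P_{ub}(q)=W_b(P_u(q))=0$ by induction, and $P_u(Y)w^2=W_*(P_u(q))=0$.
\end{proof}

Given $V$ and $V'$ as in \S3, let $\cI\subseteq(V\otimes V')^d$ be spanned by the products $\xi P$, where $\xi\in V\otimes V'$ and $P$ is a row of some $P_u$. It is preserved by right multiplication by each $Q_b$, and by $B$-linear maps applied to the two tensor factors.

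\begin{lem}\label{syzygy}
If $\eta_b\in(V\otimes V')^d$ and $\sum_{b\in\cB\cup\{*\}}\eta_b(W_b-Q_b)\in\cI$, then every $\eta_b$ lies in $\cI$.
\end{lem}

\begin{proof}
We have $(V\otimes V')^d/\cI=V\otimes_BM\otimes_BV'$ for a $B$-bimodule $M$ on which the $Q_b$ act as endomorphisms. Let $\delta(x)$ be the least dimension of a $B$-subspace $L$ such that the class of $x$ lies in $L\otimes_BM\otimes_BV'$. This function is subadditive, satisfies $\delta(x^{\oplus n})=n\delta(x)$, and is not increased by $B$-linear maps or by the $Q_b$. By Proposition \ref{extract},
$$(m-2)\max_b\delta(\eta_b)\le\delta\Big(\sum_b\eta_bW_b\Big)\le|\cB|\max_b\delta(\eta_b).$$
Hence all $\delta(\eta_b)$ vanish.
\end{proof}

\section{A valued division ring}

In this section we choose $\sM$ and show that $R$ is local.

Let $\cF$ be the free product over $k$ of $k[\Gamma\times\langle w\rangle]$ and the free algebra on $\{s\}\cup\cG$. Grade it by the exponent of $w$. Let $\cF^+$ be the sum of the components of nonnegative degree, and let $\tau$ be conjugation by $w$. The relations (P1)--(P3) lie in $\cF^+$, and modulo $w$ they are $k\Gamma$-linear. Let $N$ be the $k\Gamma$-module generated by $s$ and $\cG$, with the relations
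$$(\gamma-1)s=0\ \ (\gamma\in F_1),\qquad H_gs=0,\qquad S^i_\omega y_i=0,\qquad(W_b-Q_b)q=0,\qquad P_\emptyset q=0,$$
where $b\in\cB\cup\{*\}$. Factoring $\cF^+$ by $w$ and all $\tau$-translates of these relations gives $T(N^{(\mathbb Z)})\rtimes\Gamma$, where $N^{(\mathbb Z)}$ is a direct sum of copies of $N$ shifted by $\tau$. Put $K=K(N^{(\mathbb Z)})$.

\begin{lem}\label{computable}
The division ring $K$ is computable, uniformly in $\sM$.
\end{lem}

\begin{proof}
By Lemma \ref{lift}(2) it suffices to compute the $k$-linear relations among finitely many elements of $N$. We treat separately the summands generated by $s$, $y_i$, and $q$.

Let $(X_b)$ be a standard family. Measure word length in the letters $p_{b,j}$ on each left coset of the group they generate, starting from a chosen representative. Suppose that $z=\sum x_bX_b$, where the $x_b\in k\Gamma$ are supported in length at most $h$. If $g$ has length $h$, then $gp_{b,j}$ has length $h+1$ for $j=1$ or $j=2$. Its coefficient in $z$ is, up to sign, the coefficient of $g$ in $x_b$. So the $x_b$ are supported in smaller length than $z$, and they can be recovered from $z$ by linear operations, longest terms first.

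Iterating this procedure recovers the $\xi_\omega$ from $\sum\xi_\omega S^i_\omega$, which deals with $y_i$. For $s$ the same procedure works in $k[\Gamma/F_1]$. One uses the group generated by $F_1$ and the letters of the $H_g$, and counts only the latter letters in the length.

Let $N'$ be the quotient of $k[F\times F_2]^d$ by the rows of all the $P_u$. Such a row has entries $0$ or $S^i_\omega$ with $|\omega|=|u|$, where $i$ depends only on the coordinate. Recovering the coefficients of the $S^i_\omega$ therefore reduces computation in $N'$ to linear algebra over $k$ involving finitely many $u$. Finally, the summand generated by $q$ is the quotient of $kF_3\otimes N'$ by the elements $x(W_b-Q_b)$. The procedure applies with coefficients in $N'$, because $Q_b$ does not increase length in $F_3$.
\end{proof}

Let $\Lambda$ be obtained from $\cF^+$ by universally inverting all matrices that become invertible over $K$. It is local with residue ring $K$. The automorphism $\tau$ extends to $\Lambda$, and $wx=\tau(x)w$ for all $x\in\Lambda$. Equality in $\Lambda$ is recursively enumerable, and by Lemma \ref{computable} one can decide which elements are units.

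For a program $p$ and a word $\omega$ attached to it, put $\tilde a_p=w^\ell a_p$ and $\tilde b_\omega=w^\ell b_\omega$. These lie in $\cF^+$. We shall choose $z_{p,j}\in w\Lambda$. For $j\ge1$ we then let $I_j$ be the ideal of $\Lambda$ generated by all $\tau$-translates of $w^j$, of (P1)--(P3), and of
\begin{equation}\label{trunc}
S^i_\omega(y_i)-z_{p,j}\tilde b_\omega-e_\omega .
\end{equation}
Put $I_0=\Lambda$ and $z_{p,1}=0$. Lemma \ref{lift}(1) gives $\Lambda/I_1=K$.

At the same time we define $\iota(a)\in\{0,1,\dots,\infty\}$ for each $a\in\cF^+$. At stage $j$, either $\iota(a)$ has not yet been assigned and $a\in I_j$, or $\iota(a)<j$ and we have a unit $\epsilon_j(a)$ with
$$a\equiv\epsilon_j(a)w^{\iota(a)}\pmod{I_j}.$$
Write $\iota=\iota(\tilde a_p)$, and put
$$z_{p,j+1}=\begin{cases}w^{n+1-\iota}\epsilon_j(\tilde a_p)^{-1}&\text{if $p$ is live, $\iota<j$, and $3\iota\le n$},\\0&\text{otherwise}.\end{cases}$$
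Our choices will satisfy $\epsilon_j(a)\equiv\epsilon_{j-1}(a)$ modulo $w^{j-1-\iota(a)}$. It follows that $z_{p,j+1}-z_{p,j}\in w^j\Lambda$, and so
\begin{equation}\label{chain}
I_j=I_{j+1}+w^j\Lambda .
\end{equation}

If $\iota(a)<j$, find $\delta$ with $a-\epsilon_j(a)w^{\iota(a)}\equiv\delta w^j$ modulo $I_{j+1}$, and put $\epsilon_{j+1}(a)=\epsilon_j(a)+\delta w^{j-\iota(a)}$. Otherwise find $\delta$ with $a\equiv\delta w^j$ modulo $I_{j+1}$. If $\delta$ is a unit, put $\iota(a)=j$ and $\epsilon_{j+1}(a)=\delta$. If it is not, then $\delta\in I_1=I_{j+1}+w\Lambda$, and so $a\in I_{j+1}$. We put $\iota(a)=\infty$ if no value is ever assigned.

Each $I_j$ is recursively enumerable, and we always take the first $\delta$ found by a fixed search. Thus
$$f(\sM,p_0)=3\big(\iota(\tilde a_p)+\ell(p)\big)$$
is a partial computable function of $\sM$ and $p_0$, defined when $\iota(\tilde a_p)<\infty$. Note that the alphabet $\Sigma$ does not depend on $\sM$. By Kleene's recursion theorem there is a machine $\sM$ that computes $f(\sM,\,\cdot\,)$, writing its output in unary with a new symbol. \emph{We fix this machine.} It has two properties:
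\begin{enumerate}
\item[(M1)] If $p$ is live, then $n\ge3(\iota(\tilde a_p)+\ell)$.
\item[(M2)] If $\iota(\tilde a_p)<\infty$, then $p_0\square^t$ is live for some $t$.
\end{enumerate}

\begin{lem}\label{flat}
For every $j\ge1$ we have $w^{j-1}\notin I_j$.
\end{lem}

\begin{proof}
Let $K(t;\tau)$ be the skew function field and let $\pi$ be a central variable. We construct a division algebra $E\supseteq K(t;\tau)$ and a homomorphism $\Lambda\to E[\pi]/(\pi^j)$ that kills $I_j$. It will fix $k\Gamma$, send $w$ to $\pi t$, carry $\tau$ to conjugation by $t$, and reduce to the residue map modulo $\pi$. This proves the lemma, and the case $j=1$ is clear.

Given such a map for $j$, lift the images of $s$ and $\cG$ to $E[\pi]/(\pi^{j+1})$, with unknown coefficients $s',y_i',q'$ of $\pi^j$. Any choice of these coefficients defines a homomorphism on $\Lambda$. Its restriction to $w\Lambda$ is independent of the choice and kills $wI_j$. The generators of $I_{j+1}$ therefore impose equations
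\begin{gather*}
(\gamma-1)(s')=0,\qquad H_g(s')=c_g,\qquad S^i_\omega(y'_i)=c_{i,\omega},\\
(W_b-Q_b)(q')=0\ \ (b\in\cB),\qquad P_\emptyset(q')=0,\qquad W_*(q')=Y',
\end{gather*}
with known right sides over $E$. Here $Y'$ is the coefficient of $\pi^j$ in $Yw^2$.

By Lemma \ref{sylv} and \eqref{slots}, the first line satisfies the hypothesis of Lemma \ref{solve}. Enlarge $E$ and solve it. The elements $S^i_\omega(y_i)$ now have the form \eqref{values}, with $Z_p=z_{p,j+1}w^\ell$. Hence all the rules hold after multiplication by $w^2$, provided that $z_{p,j+1}\tilde a_p-w^{n+1}$ maps to zero for every live $p$. By (M1), this element lies in $wI_j$ if $\iota(\tilde a_p)<j$, and in $w^{j+1}\Lambda$ otherwise.

It follows that $P_u(Y')=0$ for all $u$. By Lemma \ref{syzygy}, the second line also satisfies the hypothesis of Lemma \ref{solve}.
\end{proof}

Put $\cO=\varprojlim\Lambda/I_j$. By \eqref{chain} and Lemma \ref{flat}, each nonzero element of $\cO$ is a unit times a unique power of $w$, and $w$ is not nilpotent. So $\Omega=\cO[w^{-1}]$ is a division ring, complete for a discrete valuation $v$ with $v(w)=1$ and residue ring $K$. For $a\in\cF^+$ we have $v(a)=\iota(a)$. The relations (P1)--(P3) hold in $\Omega$. Let $D$ be the image of $R$ in $\Omega$.

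\begin{prop}\label{local}
The ring $R$ is local with residue ring $D$. It contains $k$ and the division ring $C^+=C(w)$, and $v$ is trivial on $C$.
\end{prop}

\begin{proof}
By Lemma \ref{rules}, every element of $R$ has the form $a_p$. If its image is nonzero, then (M2) allows us to take $p$ live, and \eqref{inverse} gives a left inverse. That inverse also has nonzero image, so it is left invertible as well. Thus every element outside the kernel of $R\to D$ is a unit. In particular $k\subseteq R$, so $R$ is the quotient of $\cF$ by (P1)--(P3).

Lemma \ref{lift}(1) embeds $C$ in $\cO$, hence in $D$, and then in $R$. The element $w$ commutes with $C$, and nonzero elements of $C[w]$ have finite valuation. They are therefore units of $R$.
\end{proof}

\section{An isoperimetric inequality}

\begin{notn}
The following is used in this section and the next.
\begin{enumerate}
\item $\cX=\Omega\otimes\Omega$ and $\cX_s=\Omega\otimes_{C_1}\Omega$. We write $(a\otimes b)\circ(a'\otimes b')=aa'\otimes b'b$.
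\item $\cM=\cX_s\,ds\oplus\bigoplus_{g\in\cG}\cX\,dg$, where $(a\otimes b)\,dx=a\,dx\,b$. The components of $\theta\in\cM$ are $\theta_s$ and $\theta_g$.
\item $d:\cF\to\cM$ is the derivation that kills $k[\Gamma\times\langle w\rangle]$ and sends each variable $x$ to $dx$.
\item $\cJ_0$ is the sub-bimodule generated by the differentials of (P3). The sub-bimodule $\cJ$ is generated by $\cJ_0$ and the elements $h_g=H_g(ds)-dg\,w$. The differentials of (P1) are zero.
\item $\Fil^N$ is spanned by the tensors $a\otimes b$, or the terms $a\,dx\,b$, with $v(a)+v(b)\ge N$.
\end{enumerate}
\end{notn}

We call $\zeta=\sum a\otimes b\in\cX_s$ a \emph{cycle} if $\sum(as\otimes b-a\otimes sb)=0$ in $\Omega\otimes_{C^+}\Omega$. Our aim is to write $\zeta\,ds$ in terms of the differentials of the relations, with coefficients of small rank. We first do this approximately.

\begin{lem}\label{approx}
If $\zeta$ is a cycle, then $\zeta\,ds\in\cJ+\Fil^N$ for every $N$.
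\end{lem}

\begin{proof}
The derivation $d$ extends from $\cF^+$ to $\Lambda$, with $d\Lambda\subseteq\Fil^0$. We claim that $dI_j\subseteq\cJ+\Fil^j$. Assume this for $j$. Since $I_{j+1}$ maps into $w^{j+1}\cO$, it suffices to check the generators of $I_{j+1}$. Only those in \eqref{trunc} need attention.

Modulo $\cJ$, the derivation $d$ factors through $R$, so we may differentiate \eqref{values} and \eqref{inverse}. This settles the words that are not attached to a live program. For a live program $p$, write $a=\tilde a_p$ and $\iota=v(a)$. We obtain
\begin{equation}\label{dslot}
S^i_\omega(dy_i)\equiv w^{n+1}a^{-1}d\tilde b_\omega-w^{n+1}a^{-1}\,da\,a^{-1}\tilde b_\omega\pmod\cJ .
\end{equation}
If $j\le\iota$, then $z_{p,j+1}=0$, and the right side lies in $\Fil^{n+1-2\iota}\subseteq\Fil^{j+1}$.

If $j>\iota$, then $d(z_{p,j+1}\tilde b_\omega)$ is the right side of \eqref{dslot} with $a$ replaced by $a'=\epsilon_j(a)w^\iota$. Since $a-a'\in I_j$, we have $da-da'\in\cJ+\Fil^j$ and $v(a^{-1}-a'^{-1})\ge j-2\iota$. The two expressions therefore agree modulo $\cJ+\Fil^{n+1+j-3\iota}$. As $n\ge3\iota$, the claim follows.

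Thus $d$ induces a derivation $\hat d$ from $\cO$, and hence from $\Omega$, to $\varprojlim\cM/(\cJ+\Fil^N)$. It kills $C^+$, so $a\otimes b\mapsto a\,\hat db$ is defined on $\Omega\otimes_{C^+}\Omega$. Applying this map to the equation defining a cycle shows that $\zeta\,ds$ vanishes in the inverse limit.
\end{proof}

From now on we allow rectangular matrices with entries in $\cX$, $\cX_s$, or $\cM$. An $e\times e'$ matrix over $\cX$ is regarded as a tensor in $\Omega^e\otimes\Omega^{e'}$, and similarly for $\cX_s$. Put $V_a=\Omega/w^a\cO$, which is a $C$-space on both sides. For such a matrix $x$, let
$$\rho_N(x)=\max_{a+b=N}\ \big(\text{rank of the image of $x$ in $V_a^e\otimes V_b^{e'}$}\big),$$
and let $\rho_\infty(x)=\rk x$. For $\cX_s$, tensor products and ranks are taken over $C_1$. For a tuple of matrices we add the values of $\rho_N$.

The function $\rho_N$ is subadditive, increases with $N$, vanishes on $\Fil^N$, and satisfies $\rho_N(x^{\oplus r})=r\rho_N(x)$. Moreover
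\begin{equation}\label{shift}
\rho_N\big(x\circ(a\otimes b)\big)\le\rho_N(x)\qquad\text{if }v(a)+v(b)\ge0 .
\end{equation}
For $N=\infty$ no condition on $a$ and $b$ is needed, and we put $\Fil^\infty=0$.

A matrix $\theta$ over $\cJ_0$ can be written as
\begin{equation}\label{theta}
\theta=\Big(\sum_{b\in\cB\cup\{*\}}\eta_b(W_b-Q_b)+\eta_\emptyset P_\emptyset\Big)dq-\eta_*\,d(Yw^2).
\end{equation}
Let $\bar\eta$ be the signed sum of the coordinates of $\eta_*$ at which $Y$ has entry $\pm y_1s$. Then $\theta_s$ is the image of $-\bar\eta\circ(y_1\otimes w^2)$. Let $\operatorname{supp}\bar\eta$ be the left $C_1$-span of the right support of $\bar\eta$.

\begin{prop}\label{estimate}
For $N\le\infty$ we have $\rho_N(\theta_s)\le2\sum_{g\in\cG}\rho_N(\theta_g)$. Moreover
$$\dim_{C_1}\operatorname{supp}\bar\eta\le2\sum_{g\in\cG}\rk\theta_g .$$
\end{prop}

\begin{proof}
Put $r_q=\sum_l\rho_N(\theta_{q_l})$ and $r_y=\rho_N(\theta_{y_1})+\rho_N(\theta_{y_2})$.

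\emph{Step 1: bounding $\eta_*$ modulo $\cI$.} For a $d$-tuple $x$ of matrices over $\cX$, define
$$\|x\|=\inf\{\rho_N(x')/r\ :\ r\ge1,\ x'\equiv x^{\oplus r}\bmod\cI\}.$$
This function is subadditive, and $\sum_b\|\eta_bQ_b\|\le c\max_b\|\eta_b\|$. We claim that
\begin{equation}\label{robust}
(m-2)\|\eta_{b_0}\|\le\Big\|\sum_b\eta_bW_b\Big\|\qquad\text{for every }b_0 .
\end{equation}
For $N=\infty$ this follows from Proposition \ref{extract}, since $\alpha\otimes\beta$ preserves $\cI$ and does not increase rank.

For finite $N$, choose a right and a left $C$-linear section of $\cO\to K$. These identify each tensor factor $\Omega$, as a filtered $C$-space, with Laurent series over $K$. Modulo $\Fil^N$ the $\eta_b$ have only finitely many coefficients. Apply Proposition \ref{extract} to $B$-spaces containing the supports of these coefficients, and let $\alpha$ and $\beta$ act coefficientwise. They preserve $\cI$ and the filtrations, so they do not increase $\rho_N$. This proves \eqref{robust}.

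By \eqref{theta} and \eqref{robust} we have $(m-2-c)\max_b\|\eta_b\|\le r_q$, and so $\|\eta_*\|\le r_q$. Given $\varepsilon>0$, choose $r$ and $\eta'$ with
$$\eta_*^{\oplus r}-\eta'\in\cI,\qquad\rho_N(\eta')\le r(r_q+\varepsilon).$$
Express $\eta_*^{\oplus r}-\eta'$ in terms of rows of the $P_u$. A row ending in a non-accepting state contributes nothing to $\bar\eta$ or to $\eta_*\,d(Yw^2)$. Every other row corresponds to a rule $\varrho$. Let $\chi_\varrho$ be the total coefficient of the rows corresponding to $\varrho$.

\emph{Step 2: the matrix of the rules.} For $\nu=(i,\omega)$ write $[\nu]=[\omega]_i$, $S_\nu=S^i_\omega$, $y_\nu=y_i$, and $|\nu|=|\omega|$. The rule $\varrho$ has the form $\sum_\nu[\nu]A_{\nu\varrho}=\text{constant}$. The corresponding row sends $d(Yw^2)$ to
\begin{equation}\label{drule}
\sum_\nu S_\nu(dy_\nu)A_{\nu\varrho}w^2+t_\varrho\,ds\,w^2 .
\end{equation}
Here $t_\varrho=\pm[p,j-1,2]$ if $\varrho$ is the rule $[p,j,2]=[p,j-1,2]s$, and $t_\varrho=0$ otherwise.

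For words of length $h$ there are $2|\cA|^h$ unknowns and equally many rules. With arbitrary constants on the right, (R1)--(R5) determine the unknowns from the $Z_p$. Rule (R6) then determines $Z_p$, upon division by $a_p$ or by $1$. Hence $A$ is a direct sum of finite matrices that are invertible over $\Omega$.

If $t_\varrho\neq0$, then $\varrho$ is attached to a live program $p$, and $v(t_\varrho)\ge n+1-\iota$, where $\iota=v(\tilde a_p)$. The elimination just described shows that each $(A^{-1})_{\varrho\nu}$ has the form $f+f'a_p^{-1}f''$, where $f,f',f''$ have valuation at least $-\ell$. Its valuation is thus at least $-2\ell-\iota$. By (M1),
\begin{equation}\label{integral}
v(t_\varrho)+v\big((A^{-1})_{\varrho\nu}\big)\ge0 .
\end{equation}

\emph{Step 3: conclusion.} Put $\xi_\nu=\sum_\varrho\chi_\varrho\circ(1\otimes A_{\nu\varrho}w^2)$, so that
\begin{equation}\label{chi}
\chi_\varrho\circ(1\otimes w^2)=\sum_\nu\xi_\nu\circ\big(1\otimes(A^{-1})_{\varrho\nu}\big).
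\end{equation}
By \eqref{drule}, the tensor $\sum_\omega\xi_{(i,\omega)}S^i_\omega$ differs from $-\theta_{y_i}^{\oplus r}$ by the $y_i$-component of $\eta'\,d(Yw^2)$. Now \eqref{slots} and \eqref{shift} give
$$\rho_N(\xi_\nu)\le\kappa^{-|\nu|-1}r(r_y+r_q+\varepsilon).$$
There are at most $4|\cA|^{2h}$ pairs $(\varrho,\nu)$ of length $h$, and $\sum_h4|\cA|^{2h}\kappa^{-h-1}\le8/\kappa\le1$.

By \eqref{drule} and \eqref{chi}, the tensor $-\theta_s^{\oplus r}$ is the sum of the $s$-component of $\eta'\,d(Yw^2)$ and the image of
$$\sum_{\varrho,\nu}\xi_\nu\circ\big(t_\varrho\otimes(A^{-1})_{\varrho\nu}\big).$$
Using \eqref{shift} and \eqref{integral}, and dividing by $r$, we obtain $\rho_N(\theta_s)\le r_y+2r_q+2\varepsilon$. This proves the first assertion.

For the second, take $N=\infty$. The tensor $\bar\eta^{\oplus r}$ is a signed sum of coordinates of $\eta'$ and of terms $\chi_\varrho S^1_\omega$, one for each rule that multiplies by $s$. The right support of $\chi_\varrho S^1_\omega$ lies in the $C_1$-span of the right support of $\chi_\varrho$. By \eqref{chi},
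$$r\dim_{C_1}\operatorname{supp}\bar\eta\le\rho_\infty(\eta')+\sum_\varrho\rk\chi_\varrho\le r(r_y+2r_q+2\varepsilon).$$
Let $\varepsilon$ tend to zero.
\end{proof}

\begin{prop}\label{iso}
Let $N\le\infty$, and let $\zeta$ be a matrix over $\cX_s$. Suppose that
\begin{equation}\label{fill}
\zeta\,ds\equiv\theta+\sum_{g\in\cG}\xi_gh_g\pmod{\Fil^N},
\end{equation}
where $\theta$ is as in \eqref{theta} and the $\xi_g$ are matrices over $\cX$. Then $\sum_g\rho_N(\xi_g)\le\frac14\rho_N(\zeta)$. If $N=\infty$, then also $\dim_{C_1}\operatorname{supp}\bar\eta\le\frac12\rk\zeta$.
\end{prop}

\begin{proof}
Put $x=\sum_g\rho_N(\xi_g)$. The $g$-component of \eqref{fill} gives $\rho_N(\theta_g)\le\rho_N(\xi_g)$. The $s$-component, together with Lemma \ref{sylv} and Proposition \ref{estimate}, gives
$$(6|\cG|+1)\rho_N(\xi_g)\le\rho_N(\zeta)+2x$$
for each $g$. Hence $6x\le\rho_N(\zeta)+2x$. The last assertion follows from Proposition \ref{estimate}.
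\end{proof}

\begin{prop}\label{exact}
If $\zeta$ is a cycle, then $\zeta\,ds\in\cJ$.
\end{prop}

\begin{proof}
By Lemma \ref{approx} we can solve \eqref{fill} for each finite $N$, say with $\theta^N$ and $\xi_g^N$. Proposition \ref{iso} gives $\rho_N(\xi^N_g)\le\frac14\rk\zeta$. Applied to differences, it gives $\rho_N(\xi_g^{N'}-\xi_g^N)=0$ for $N'\ge N$.

The images of $\xi_g^{2a}$ in $V_a\otimes V_a$ are thus compatible and have bounded rank. Once the rank is constant, the projections $V_{a+1}\to V_a$ induce isomorphisms of their supports. Since $\Omega=\varprojlim V_a$, these tensors are the images of a single $\xi_g\in\cX$, and $\rho_N(\xi_g-\xi^N_g)=0$ for all $N$. Put $\theta=\zeta\,ds-\sum_g\xi_gh_g$. Then $\rho_N$ vanishes on every component of $\theta-\theta^N$. We show that $\theta\in\cJ_0$.

We use the following observation. Let $I$ be a left submodule of $(k\Gamma)^e$, and suppose that the image of $x\in\cX^e$ lies in $(V_a\otimes V_a)I$ for every $a$. Then $x\in\cX I$. Indeed, the $C$-spans of the supports of $x$ are finite-dimensional, so they embed in $V_a$ for large $a$. We may then apply $C$-linear maps $V_a\to\Omega$ that invert these embeddings.

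Apply the observation to the $q$-components of $\theta$ and the rows of $W_b-Q_b$ and $P_\emptyset$. After subtracting one element of $\cJ_0$ from $\theta$ and from every $\theta^N$, we may assume that these components vanish.

For large $N$, Lemma \ref{syzygy} then shows that the coefficient $\eta_*$ of $\theta^N$ lies in $\cI$ when read in $V_a\otimes V_a$. By \eqref{drule}, the image of $\theta_{y_i}$ lies in $\sum_\omega(V_a\otimes V_a)S^i_\omega$. The observation gives $\theta_{y_i}\in\sum_\omega\cX S^i_\omega$. The elements \eqref{drule} lie in $\cJ_0$, by the proof of Lemma \ref{rules}, and $A$ is invertible. After a further subtraction we may therefore assume that $\theta_g=0$ for every $g\in\cG$.

Now Proposition \ref{estimate} gives $\rho_N(\theta_s)=\rho_N(\theta^N_s)=0$ for all $N$. Hence $\theta_s=0$.
\end{proof}

\section{Finitely presented division algebras}

\begin{proof}[Proof of Theorem \ref{main}]
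If $k$ is finite, replace it by a rational function field over $k$. We may then use Notation \ref{basic}. The division ring $D$ contains $kF_1$, so it satisfies no polynomial identity and is infinite-dimensional over its center. By Lemma \ref{rules}, it remains to show that $R\to D$ is injective.

\emph{A finite-dimensional space closed under fillings.} Let $\zeta\in D\otimes_{C_1}D$ be a cycle. By Proposition \ref{exact} we can write
\begin{equation}\label{filling}
\zeta\,ds=\theta+\sum_g\xi_gh_g .
\end{equation}
Applying $D$-linear retractions $\Omega\to D$ to both tensor factors, we may take all the coefficients $\eta_b,\eta_\emptyset,\xi_g$ over $D\otimes D$. Proposition \ref{iso}, applied with $\zeta=0$, shows that $\bar\eta=\bar\eta(\zeta)$ is determined by $\zeta$. It is therefore a left $D$-linear function of $\zeta$.

For a finite-dimensional left $C_1$-subspace $U\subseteq D$, put
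$$U^+=\sum_\zeta w^2\operatorname{supp}\bar\eta(\zeta),$$
where $\zeta$ runs over the cycles in $D\otimes_{C_1}U$. These cycles form a finite-dimensional left $D$-space. A column made from a basis of this space is a tensor of rank at most $\dim_{C_1}U$. Proposition \ref{iso} thus gives
$$\dim_{C_1}U^+\le\tfrac12\dim_{C_1}U .$$
The operation $U\mapsto U^+$ preserves inclusions. For any finite-dimensional $U_0$, the spaces $U_{j+1}=U_0+U_j^+$ therefore increase and have dimension at most $2\dim U_0$. They stabilize at a space $U\supseteq U_0$ with $U^+\subseteq U$.

\emph{Lifting cycles.} For such a space $U$, consider the map of free left $R$-modules
$$\partial:R\otimes_{C_1}U\longrightarrow R\otimes_{C^+}D,\qquad a\otimes b\longmapsto as\otimes b-a\otimes sb.$$
The kernel of its reduction modulo the maximal ideal consists of cycles. We claim that each such cycle $\zeta$ lifts to $\ker\partial$.

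Form $\widetilde\cM=(R\otimes_{C_1}D)\,ds\oplus\bigoplus_g(R\otimes D)\,dg$, and extend $\partial$ by $\partial(a\,dx\,b)=ax\otimes b-a\otimes xb$. For $f\in\cF$ we have $\partial(a\,df\,b)=af\otimes b-a\otimes fb$, by telescoping. Thus $\partial$ kills all multiples of the differentials of the defining relations.

Choose a right $C^+$-linear section $\sigma:D\to R$. Apply $\sigma\otimes1$ to the coefficients $\eta_b,\eta_\emptyset,\xi_g$, and form the right side of \eqref{filling} with these new coefficients. We obtain $\tilde\zeta\in\widetilde\cM$, which lifts $\zeta\,ds$ and is killed by $\partial$.

In the differentials of (P2) and (P3), every term has its left coefficient in $k\Gamma$, except for the terms $\pm y_1\,ds\,w^2$. Since $\sigma$ is right $C^+$-linear, it follows that
$$\tilde\zeta=\Big((\sigma\otimes1)\zeta+(\sigma\otimes1)\big(\bar\eta\circ(y_1\otimes w^2)\big)-\big((\sigma\otimes1)\bar\eta\big)\circ(y_1\otimes w^2)\Big)\,ds .$$
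This lies in $(R\otimes_{C_1}U)\,ds$, because $U^+\subseteq U$. The claim is proved.

\emph{Injectivity.} Since $R$ is local, lifts of a basis of the reduced kernel extend to a basis of $R\otimes_{C_1}U$. The remaining basis elements have images that are independent modulo the maximal ideal. These images are therefore part of a basis of $R\otimes_{C^+}D$, and so $\operatorname{coker}\partial$ is free. The multiplication map $\operatorname{coker}\partial\to D$ then lifts to $R$. We obtain a left $C^+$-linear section $\lambda:D\to R$ with
$$\lambda(sb)=s\lambda(b)\qquad\text{for all }b\in U.$$

Let $f\in R$ have zero image in $D$. Write $f$ as a sum of monomials $c_0sc_1\cdots sc_h$ with $c_j\in C^+$. Choose $U_0$ to contain the images of all the suffixes $c_jsc_{j+1}\cdots sc_h$. Then $f\lambda(1)=\lambda(0)=0$. Since $\lambda(1)$ is a unit, $f=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
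To decide whether an element $a$ of $D$ is zero, enumerate the consequences of the defining relations until either $a=0$ or an equation $ba=1$ appears. For the second statement, note that a finite presentation of $D$ as a ring yields one as a $k$-algebra, upon identifying field generators of $k$ with their expressions in $D$. The element $w$ is transcendental over $k$, since $v$ is trivial on $k$ and $v(w)=1$.
\end{proof}

\section{Questions}

\begin{quest}
Is there a finitely presented infinite-dimensional division algebra that is algebraic?
\end{quest}

This would combine Theorem \ref{main} with \cite{O1}. By \cite{Am}, any finitely presented example over an uncountable field would be of this kind. Our method needs a nontrivial valuation that is trivial on the base field, so it cannot give such an example.

\begin{quest}
Does every finitely generated division ring with solvable word problem embed in a division ring that is finitely presented as a ring?
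\end{quest}

Solvability of the word problem is necessary, by the proof of Corollary \ref{cor}. One might try to include the given division ring among the constants $C$.

\begin{quest}
Can a finitely generated infinite-dimensional division algebra have subexponential growth?
\end{quest}

This is a weak form of \cite[Question 2]{BSS}. Every estimate in \S3 comes from a free subgroup, so an answer will need other ideas.

\begin{thebibliography}{99}
\bibitem{Am} S. A. Amitsur, Algebras over infinite fields, \emph{Proc. Amer. Math. Soc.} 7 (1956), 35--48.
\bibitem{AKPR} A. Atkarskaya, A. Kanel-Belov, E. Plotkin, and E. Rips, Group-like small cancellation theory for rings, \emph{Internat. J. Algebra Comput.} 33 (2023).
\bibitem{BSS} J. P. Bell, L. W. Small, and A. Smoktunowicz, Primitive algebraic algebras of polynomially bounded growth, arXiv:1011.4133.
\bibitem{Co} P. M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.
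\bibitem{DHS} W. Dicks, D. Herbera, and J. S\'anchez, On a theorem of Ian Hughes about division rings of fractions, \emph{Comm. Algebra} 32 (2004), 1127--1149.
\bibitem{DRS} B. Durand, A. Romashchenko, and A. Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012), 731--764.
\bibitem{FR} M. Fortin and C. Reutenauer, Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank, \emph{S\'em. Lothar. Combin.} 52 (2004), B52f.
\bibitem{GL} K. R. Goodearl and E. S. Letzter, Skew fields not finitely generated as algebras, arXiv:2604.18480.
\bibitem{Hi} G. Higman, Subgroups of finitely presented groups, \emph{Proc. Roy. Soc. London Ser. A} 262 (1961), 455--475.
\bibitem{Hu} I. Hughes, Division rings of fractions for group rings, \emph{Comm. Pure Appl. Math.} 23 (1970), 181--188.
\bibitem{IQS} G. Ivanyos, Y. Qiao, and K. V. Subrahmanyam, Non-commutative Edmonds' problem and matrix semi-invariants, \emph{Comput. Complexity} 26 (2017), 717--763.
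\bibitem{Kur} A. Kurosh, Ringtheoretische Probleme, die mit dem Burnsideschen Problem \"uber periodische Gruppen in Zusammenhang stehen, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 5 (1941).
\bibitem{Le} J. Lewin, Fields of fractions for group algebras of free groups, \emph{Trans. Amer. Math. Soc.} 192 (1974), 339--346.
\bibitem{LL} J. Lewin and T. Lewin, An embedding of the group algebra of a torsion-free one-relator group in a field, \emph{J. Algebra} 52 (1978), 39--74.
\bibitem{MW} J. P. McCammond and D. T. Wise, Coherence, local quasiconvexity, and the perimeter of 2-complexes, \emph{Geom. Funct. Anal.} 15 (2005), 859--927.
\bibitem{O1} OpenAI, A counterexample to Kurosh's division-ring problem, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem{O2} OpenAI, An infinite finitely presented periodic group, preprint, September 2026, \texttt{github.com/openai/math}.
\end{thebibliography}
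\end{document}
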